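\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\title{Delocalisation of Square Ice and the Six-Vertex Model\\ under Non-Planar Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the height function of square ice remains delocalised when the model is perturbed by a weak finite-range interaction which is even and monotone. The same holds for the six-vertex model whenever $\max(a,b)\le c$ and $\Delta>0$. The perturbation may be many-body, and it need not preserve planarity or integrability. The proof compares two replicas and shows that the rare connections which jump over a level line can be traded for connections through saddle points. Conditioning on a pivotal event may freeze the surface locally. We remove this obstruction by reflecting the surface at levels which the event does not see.
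\end{abstract}

\section{Introduction}

\subsection{Outline}

A uniformly random graph homomorphism from $\Z^2$ to $\Z$ is the height function of square ice. It is a basic example of a discrete surface which is rough: its fluctuations diverge with the size of the system. According to the universality picture, roughness should survive small changes in the local weights, and should not depend on the model being solvable or planar.

The known proofs depend on at least one of these two features. Delocalisation of square ice was established by Chandgotia, Peled, Sheffield and Tassy \cite{CPST}, using Sheffield's cluster swapping and his theorem on the non-coexistence of infinite clusters \cite{She}. The variance was shown to be logarithmic in \cite{DHLRR}. For other six-vertex weights, delocalisation was obtained by Lis \cite{Lis}, by Duminil-Copin, Karrila, Manolescu and Oulamara \cite{DKMO}, and in the whole range $\max(a,b)\le c\le a+b$ by Glazman and Lammers \cite{GL}. Lammers \cite{Lam} treated convex potentials on cubic planar graphs. In the percolation arguments, a circuit of width one separates its interior from its exterior. An interaction of longer range destroys this property, however weak it is. Nor can the geometry simply be ignored, since homomorphisms on $\Z^2\times\{0,1\}^k$ are localised for large $k$ \cite{Pel}.

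Multiscale methods do not require planarity. They apply near a Gaussian model \cite{FS,BPR} or near free fermions, as in the work of Giuliani, Mastropietro and Toninelli on interacting dimers \cite{GMT} and its extensions \cite{GRT,LL}. For the six-vertex model, the free-fermion case is $\Delta=0$, while square ice has $\Delta=1/2$.

Here we prove the stability of delocalisation under monotone perturbations, at every $\Delta>0$ with $\max(a,b)\le c$. To our knowledge, it was not previously known for any non-planar perturbation of square ice.

\subsection{The model -- definition and notation}

We write $|x|$ for the $\ell^1$ norm, $\Lambda_n:=[-n,n]^2\cap\Z^2$ and $\bbL:=\{x\in\Z^2:|x|\text{ even}\}$. A \emph{height function} is a map $h:\Z^2\to\Z$ with $h_0$ even and $|h_x-h_y|=1$ for nearest neighbours. The set $\Omega$ of height functions is closed under $\vee$, under $\wedge$, and under the reflections $h\mapsto 2j-h$ with $j\in\Z$.

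A unit square has a diagonal of type 1, parallel to $(1,1)$, and one of type 2, parallel to $(1,-1)$. A height function changes along at most one of them. Give the square weight $\alpha_i$ if $h$ changes along the diagonal of type $i$, and weight $1$ otherwise. This is the six-vertex model with $\alpha_1=a/c$ and $\alpha_2=b/c$. We assume throughout that
\begin{equation}\label{eq:weights}
0<\alpha_1,\alpha_2\le1,\qquad \delta:=\tfrac12(\alpha_1^2+\alpha_2^2-1)>0 .
\end{equation}
The second condition says that $\Delta=(a^2+b^2-c^2)/(2ab)$ is positive. Square ice is the case $\alpha_1=\alpha_2=1$.

Fix $r\ge1$, and set $X:=\Lambda_r$ and $R:=4r$. A function $\Phi:\Omega\to\mathbb R$ is an \emph{admissible perturbation of range $r$} if it is
\begin{enumerate}[label=(\roman*),noitemsep]
\item local: it depends only on the differences $h_x-h_y$ with $x,y\in X$;
\item even: $\Phi(-h)=\Phi(h)$;
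\item monotone: $\Phi(h\vee h')+\Phi(h\wedge h')\le\Phi(h)+\Phi(h')$.
\end{enumerate}
In the \emph{perturbed model}, the six-vertex weights are multiplied by $\prod_x\exp[-\Phi(h_{x+\cdot}-h_x)]$. Its weight is thus a product of factors indexed by the unit squares and by the translates of $X$. We call these sets \emph{cells}. Each cell has diameter at most $R$, and each factor is even and log-supermodular.

We denote by $\mu^\xi_\Lambda$ the resulting measure on height functions which agree with $\xi\in\Omega$ outside the finite set $\Lambda$. A \emph{Gibbs measure} is a probability measure on $\Omega$ with these conditional laws.

\subsection{Delocalisation beyond planarity}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:weights} and let $r\ge1$. There exists $\ep=\ep(\alpha_1,\alpha_2,r)>0$ such that, for every admissible perturbation of range $r$ with $\|\Phi\|_\infty\le\ep$, the perturbed model has no $\bbL$-invariant Gibbs measure.
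\end{theorem}

In finite volume, this takes the following form.

\begin{corollary}\label{cor:main}
Under the same assumptions, for every $K$,
\[
\lim_{n\to\infty}\ \sup_{\xi\in\Omega,\ m\in\Z}\ \frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\mu^\xi_{\Lambda_n}\big[\,|h_x-m|\le K\,\big]=0 .
\]
In particular, the average over $\Lambda_n$ of the second moment of the height diverges, whatever the boundary condition.
\end{corollary}

\noindent{\bf Remarks.}
\begin{enumerate}
\item Every sum $\sum_{x,y\in X}W_{x,y}(h_x-h_y)$ of even convex pair potentials is admissible. More generally, if $\Psi$ is any function satisfying (i) and (ii), then $\Psi+\|\Psi\|_\infty\sum_{x,y\in X}(h_x-h_y)^2$ is admissible. Indeed, it suffices to check (iii) on two single-site moves, where the quadratic term dominates. For each $r$, the theorem therefore covers a non-empty \emph{open} set in the space of even local interactions. Condition (iii) is the one under which Lammers and Tassy \cite{LT} study the surface tension.
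\item Some smallness is needed. A strong admissible interaction along the diagonals leads to $c>a+b$, where the surface is localised \cite{GP}.
\item We do not obtain a rate of divergence, and we do not remove (iii).
\end{enumerate}

\subsection{Proof idea of Theorem~\ref{thm:main}}

Let us recall the planar mechanism \cite{She,CPST}. Suppose that an invariant Gibbs measure exists. Translating it by one step and raising it by one unit gives a second one. The difference $g$ of independent samples from the two is even-valued, and its law is symmetric about $1$, up to a translation. Finite clusters of $\{g\ge2\}$ can be reflected, so this asymmetry with respect to $0$ forces $\{g\ge2\}$ to percolate. Likewise $\{g\le0\}$ percolates, and in the plane the two cannot coexist.

In the perturbed model, one only learns that $\{g\ge2\}$ percolates with the help of rare \emph{jumps} of length at most $R$. Coexistence is then no longer absurd. There is, however, some room in the planar argument. Call a unit square a \emph{saddle} if $g=2$ on one diagonal and $g=0$ on the other. When $\Delta>0$, a positive fraction of the saddles is needed by neither side, and we may allot these to $\{g\ge2\}$. We show that this gain outweighs the loss of all jumps, by a differential inequality in the manner of Aizenman and Grimmett \cite{AG}.

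Such an inequality rests on a local modification near a pivotal point, a step which is delicate even for independent percolation \cite{BBR}. Here there is no finite energy: the surroundings may force the surface to be steep, and then no local modification exists. The main new step is Lemma~\ref{lem:flat}, which shows that \emph{conditionally on pivotality}, both replicas are nearly flat with probability bounded below. Its basis is that a very high or very low region of $g$ is enclosed by a thick band of constant sign. Connectivity ignores what happens inside the band, so the region may be reflected.

\paragraph{Organization of the paper}
Section~\ref{sec:rep} introduces the two replicas and a reflection inequality. Section~\ref{sec:circ} shows that infinite clusters contain circuits, without assuming planarity, and deduces that extreme levels do not percolate. Section~\ref{sec:proof} proves the theorem, and Section~\ref{sec:disc} lists some questions. The Appendix constructs a positively associated Gibbs measure.

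\section{Two replicas and the reflection inequality}\label{sec:rep}

\subsection{The replicas}

We argue by contradiction. Until the end of Section~\ref{sec:proof}, we assume that $\|\Phi\|_\infty\le\ep\le1/10$ and that an $\bbL$-invariant Gibbs measure exists. The following statement is proved in the Appendix.

\begin{proposition}\label{prop:assoc}
If an $\bbL$-invariant Gibbs measure exists, then there is one which is positively associated and weakly mixing.
\end{proposition}

Fix such a measure $\mu$. The map $(Th)_x:=h_{x+e_1}+1$ sends Gibbs measures to Gibbs measures, and $T^2\mu$ is $\mu$ raised by $2$. Let $(h,h')$ have law $\bbP:=T\mu\otimes\mu$, which is ergodic under $\bbL$, and set
\[
g:=h-h',\qquad S:=h+h'.
\]
Both fields are even-valued. Along each nearest-neighbour edge one of them changes by $\pm2$ and the other is constant. The pair $(Th',Th-2)$ also has law $\bbP$, so
\begin{equation}\label{eq:sym}
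(2-g_{x+e_1})_{x\in\Z^2}\ \text{ has the same law as }\ (g_x)_{x\in\Z^2}.
\end{equation}

We shall use two further facts. First, by the Gibbs property, changing $(h,h')$ at finitely many sites, within $\Omega^2$, takes events of positive probability to events of positive probability. Second, almost surely,
\begin{equation}\label{eq:sublinear}
|h_x|+|h'_x|=o(|x|).
\end{equation}
Indeed, by the ergodic theorem, the sites where the heights exceed a large constant have small density, and the heights are Lipschitz. Hence, for every even $m$, the height functions $h\vee(m-|\cdot|)$ and $h\wedge(m+|\cdot|)$ differ from $h$ at finitely many sites.

\subsection{The marked graph}

A site is \emph{positive} if $g>0$ there. Attach independent \emph{marks}, each open or closed, to the sites and the diagonals of $\Z^2$. The \emph{jump mark} at $x$ is open with probability $p_x$, and the mark of a diagonal $d$ is open with probability $q_d$. We still write $\bbP$ for the joint law.

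Let $G$ be the graph on the positive sites in which two sites are adjacent if
\begin{itemize}[noitemsep]
\item they are nearest neighbours, or
\item they are the endpoints of a diagonal whose mark is open, or
\item they both lie in $x+X$ for some $x$ whose jump mark is open.
\end{itemize}
The \emph{initial parameters} are
\begin{equation}\label{eq:init}
p_x=p^*:=1-e^{-4\ep},\qquad q_d=1-\alpha_i^2+\delta/2\quad\text{for $d$ of type $i$}.
\end{equation}
The \emph{$R$-clusters} of a set of sites are its components when sites at distance at most $R$ are declared adjacent. The set \emph{$R$-percolates} if it has an infinite $R$-cluster.

\subsection{Flips}

Let $\psi\in\{g,S\}$ and let $j$ be even. On each nearest-neighbour component of $\{\psi\ne j\}$, the sign of $\psi-j$ is constant. To \emph{flip} the component is to replace $\psi$ by $2j-\psi$ on it, while keeping the other of the two fields fixed. The result is again a pair of height functions. For $\psi=g$ this is cluster swapping \cite{She}.

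\begin{lemma}[Reflection inequality]\label{lem:refl}
Assume one of the following:
\begin{enumerate}[label=(\alph*),noitemsep]
\item almost surely, $\{\psi>j\}$ does not $R$-percolate;
\item $\psi=g$, $j=0$, and almost surely $G$ has no infinite cluster at the initial parameters.
\end{enumerate}
Let $\calA\subset\Omega^2$ be invariant under flipping any finite component of $\{\psi\ne j\}$. Then, for every finite $F\subset\Z^2$,
\[
\bbP[\calA\cap\{\psi\le j\text{ on }F\}]\ge2^{-|F|}\,\bbP[\calA].
\]
The same holds in case (a) with $\{\psi<j\}$ in the hypothesis and $\{\psi\ge j\text{ on }F\}$ in the conclusion.
\end{lemma}

\begin{proof}
Condition on the other field, on $|\psi-j|$, and on $(h,h')$ outside $\Lambda_n$. What remains random is the collection of signs of the components contained in $\Lambda_n$. For a cell $Y$, let $W_Y$ be the product of its factors in the two replicas, viewed as a function of all the signs. It is log-supermodular. It is also invariant under reversing all signs, since this operation is $(h,h')\mapsto(h'+j,h-j)$ for $\psi=g$, and $(h,h')\mapsto(j-h',j-h)$ for $\psi=S$.

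Choose constants $0\le w_Y\le W_Y$ which do not depend on the signs. Given $(h,h')$, declare the cells \emph{active} independently, with probabilities $1-w_Y/W_Y$. In the joint law, an inactive cell has the constant weight $w_Y$.

In case (a), take $w_Y=0$. In case (b), take $w_Y=e^{-2\ep}$ for translates of $X$, which are then active with probability at most $p^*$. For a unit square, $W_Y$ does not depend on the signs unless $g$ vanishes exactly on one diagonal. If it does not depend on them, take $w_Y=W_Y$. Otherwise $S$ is constant on the square and $|g|=2$ on the other diagonal, say of type $i$. Then $W_Y=1$ if the two signs agree and $W_Y=\alpha_i^2$ if they do not, and we take $w_Y=\alpha_i^2$. With these choices, the connections between positive sites through active cells can be coupled so as to be edges of $G$.

Let $C$ be the set of sites of $\{\psi>j\}$ which are joined to $\Lambda_n^c$, within $\{\psi>j\}$, by nearest-neighbour steps and active cells. In both cases, $\bbP[C\cap F\neq\emptyset]\to0$ as $n\to\infty$. Condition further on $C$ and on the states of the cells meeting $C$. A component outside $C$ is then forced to be negative if it meets $\Lambda_n^c$, or if it meets an active cell which meets $C$. Call the remaining components outside $C$ \emph{free}.

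The law of the free signs is proportional to the product of the $W_Y$ over the cells which meet a free component and avoid $C$. It is therefore obtained from a finite, sign-symmetric, log-supermodular measure by conditioning some of the signs to be negative. By the FKG inequality \cite{FKG}, any $|F|$ free signs are all negative with probability at least $2^{-|F|}$. The event $\calA$ is determined by the conditioning. Letting $n\to\infty$ proves the claim, and the last assertion is proved in the same way.
\end{proof}

\begin{corollary}\label{cor:perc}
At the initial parameters, $G$ almost surely has an infinite cluster. Moreover, both $\{g>0\}$ and $\{g<2\}$ almost surely $R$-percolate.
\end{corollary}

\begin{proof}
Let $\pi(k):=\bbP[g_0=k]+\bbP[g_{e_1}=k]$. By \eqref{eq:sym}, $\pi(k)=\pi(2-k)$. If the first claim fails, then by ergodicity case (b) of Lemma~\ref{lem:refl} applies. Taking $\calA=\{|g_x|=k\}$ and $F=\{x\}$ gives $\pi(k)\le\pi(-k)=\pi(k+2)$ for all $k\ge2$. Since $\pi$ is summable, it vanishes for $k\ge2$, and then everywhere by symmetry. This is absurd. The second claim follows from the first and \eqref{eq:sym}.
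\end{proof}

\section{Circuits without planarity}\label{sec:circ}

We draw edges as straight segments. A closed walk \emph{surrounds} a square if its drawing avoids the square and has odd winding number around it.

For planar graphs, the next lemma is a form of Sheffield's non-coexistence theorem \cite{She}; see \cite{DRT} for another proof. We need it for graphs with crossing edges, and give a short argument. Crossing numbers modulo $2$ are also used to detect circuits in finite-range graphs in \cite{ADTW}.

\begin{lemma}\label{lem:circ}
Let $H$ be an $\bbL$-invariant, ergodic, positively associated random graph on $\Z^2$, with edges of length at most $R$. Assume that, for every box, there are two modifications of $H$ which take events of positive probability to events of positive probability:
\begin{itemize}[noitemsep]
\item one adds finitely many edges and connects all the sites of the box;
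\item the other removes finitely many edges and isolates all the sites of the box.
\end{itemize}
If $H$ has an infinite cluster, then almost surely every square is surrounded by a closed walk of $H$.
\end{lemma}

\begin{proof}
The first modification gives uniqueness of the infinite cluster, by the argument of \cite{BK,GKN}. Indeed, the number of infinite clusters is constant. If it is finite and at least two, it can be lowered. If it is infinite, one can create a cluster with at least three ends, which is impossible for an invariant percolation on $\Z^2$. The second modification then shows that the infinite cluster has one end. We also have $\theta:=\bbP[0\leftrightarrow\infty]>0$. Put $t:=\theta^2/4$.

Fix $k\ge1$. Let $x_\pm:=(\pm L,0)$ with $L$ even, and let $B_m:=(0,2m)+[-k,k]^2$. By uniqueness and positive association, $\bbP[x_-\leftrightarrow x_+]\ge4t$.

Suppose that $x_-$ and $x_+$ are connected, but that every path between them visits $(0,2m)+\Lambda_{k+R+2}$. Then removing this box leaves two distinct components which are adjacent to it and reach distance $L$ from its centre. By one-endedness and invariance, we can choose $L$ so that this has probability at most $t$ for every $m$.

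For $i\in\{0,1\}$, let $E_i(m)$ be the increasing event that some path from $x_-$ to $x_+$ avoids $B_m$ and crosses the ray $\{\frac12\}\times[2m,\infty)$ a number of times congruent to $i$ modulo $2$. A path which avoids $B_m\cup B_{m+1}$ has the same parity for $m$ and $m+1$. Hence
\begin{equation}\label{eq:parity}
\bbP[E_0(m)]+\bbP[E_1(m+1)]\ge3t .
\end{equation}
Any fixed path has parity $1$ for $m$ very negative, and parity $0$ for $m$ very large. Thus $\bbP[E_1(m)]\ge t$ for all very negative $m$, and $\bbP[E_0(m)]\ge t$ for all very large $m$.

We claim that both inequalities hold for some $m$. This is clear if $\bbP[E_1(m)]\ge t$ for all $m$. Otherwise, take $m$ with $\bbP[E_1(m)]\ge t>\bbP[E_1(m+1)]$ and use \eqref{eq:parity}.

For this $m$, positive association gives $\bbP[E_0(m)\cap E_1(m)]\ge t^2$. On this event, the two paths form a closed walk surrounding $B_m$. By invariance, $[-k,k]^2$ is surrounded with probability at least $t^2$, for every $k$. Ergodicity concludes the proof.
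\end{proof}

The lemma applies to $G$ when the parameters are translation invariant. It also applies to the graph of $R$-adjacency on $\{\psi>j\}$ or on $\{\psi<j\}$. Each of these graphs is a monotone function of $h$, of $h'$ and of the marks, separately. The two modifications are obtained by raising or lowering $h$ with a cone, as below \eqref{eq:sublinear}.

\begin{corollary}\label{cor:levels}
Set $j_0:=4R+2$. For $\psi\in\{g,S\}$, there are even numbers $j_-\le j_+$, with $j_+-j_-\le2j_0$, such that almost surely neither $\{\psi>j_+\}$ nor $\{\psi<j_-\}$ $R$-percolates. For $\psi=g$ one may take $j_\pm=\pm j_0$.
\end{corollary}

\begin{proof}
Suppose that $\{\psi>j\}$ $R$-percolates. By Lemma~\ref{lem:circ}, it contains closed walks surrounding every square. Two intersecting segments of length at most $R$ have endpoints within distance $2R$ of each other, and $\psi$ is $2$-Lipschitz. So $\{\psi<j-4R\}$ does not $R$-percolate. In the same way, if $\{\psi<j\}$ $R$-percolates then $\{\psi>j+4R\}$ does not. The claim for $g$ now follows from Corollary~\ref{cor:perc}.

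If $\{S>j\}$ $R$-percolated for all $j$, then Lemma~\ref{lem:refl} would give $\bbP[S_0\ge j]\ge1/2$ for all $j$. If it did so for no $j$, then $\bbP[S_0\le j]\ge1/2$ for all $j$. Both are impossible. Let $j_+$ be the smallest even $j$ for which it does not, and take $j_-:=j_+-j_0$.
\end{proof}

Note that $j_0$ depends only on $r$. We have no quantitative information on $\mu$, and none will be needed.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Setting of the proof}

Put $M:=4j_0+4$, $\rho:=18M$ and $Q:=\Lambda_\rho$. Two marks are \emph{near} each other if their positions differ by a vector of sup-norm at most $\rho+r$.

For $k\ge1$, let $\calN$ be the event that there is an infinite nearest-neighbour path in $\{g<j_0\}$ starting in $\Lambda_k$. Define
\[
\calE:=\calN\cap\{\text{some site of $\Lambda_k$ lies in an infinite cluster of }G\}.
\]
This event is increasing in the marks. Its first part serves to make it invariant under the flips in Lemma~\ref{lem:inv}. Note that $\calN$ is preserved when $g$ is replaced by any $\tilde g\le g\vee2$.

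For a mark $e$, let $I_e$ be the probability that $e$ is \emph{pivotal}, meaning that $\calE$ occurs when $e$ is set open and fails when it is set closed.

\begin{proposition}\label{prop:AG}
There is $C=C(\alpha_1,\alpha_2,r)$ such that the following holds. Assume that $p_y\le1/2$ for all $y$ and that $q_d\in[\delta/2,1-\delta]$ for all $d$. Then, for every $k$ and every $x$ such that $x+Q$ is disjoint from $\Lambda_k$,
\begin{equation}\label{eq:AG}
I_x\le C\sum_{d\text{ near }x}I_d+C\sum_{y\text{ near }x}p_y\,I_y .
\end{equation}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main} using Proposition~\ref{prop:AG}}

\noindent{\bf Step 1: the starting point.}
By Corollary~\ref{cor:perc}, $\{g\le0\}$ $R$-percolates. Since $g$ is $2$-Lipschitz, $\{g<j_0\}$ contains an infinite nearest-neighbour path. By the same corollary, $G$ percolates at the initial parameters. We may thus fix $k$ such that $\bbP[\calE]>0$.

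For a finite set $V$, define
\begin{equation}\label{eq:raise}
h^V_z:=h_z\vee\max_{v\in V}\big(h'_v+2-|z-v|\big).
\end{equation}
This is a height function, and by \eqref{eq:sublinear} it differs from $h$ at finitely many sites. The field $g^V:=h^V-h'$ is positive on $V$ and satisfies $g\le g^V\le g\vee2$. So the modification preserves $\calE$. Taking $V=\Lambda_{k+\rho+r}$ makes the jump marks in $\Lambda_{k+\rho}$ irrelevant. Hence $\bbP[\calE]$ is still positive for the parameters $(p(0),q(0))$ obtained from \eqref{eq:init} by setting $p_x=0$ on $\Lambda_{k+\rho}$.

\medskip\noindent{\bf Step 2: removing the jumps.}
Let $\lambda_x:=2^{-|x|}$ and, for $t\ge0$,
\[
p_x(t):=\big(p_x(0)-t\lambda_x\big)_+,\qquad q_d(t):=q_d(0)+2C\sum_{x\text{ near }d}\big(p_x(0)-p_x(t)\big).
\]
Put $\bar q_i:=1-\alpha_i^2+\delta$. Then $\bar q_1+\bar q_2=1$ and $\bar q_i\in[\delta,1-\delta]$. If $\ep$ is small, in terms of $\alpha_1,\alpha_2$ and $r$ only, then $q_d(t)\le\bar q_i$ for all $t$ and all $d$ of type $i$.

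Let $\theta(t)$ be the probability of $\calE$ for these parameters. The probability of $\calE$ is affine in each parameter, with slope $I_e$. It is Lipschitz in the parameters for the $\ell^1$ norm, and so is each $I_e$. Since the speeds $\lambda_x$ are summable, the chain rule applies. Write $\mathcal X:=\{x:p_x(t)>0\}$. Except at a discrete set of times, \eqref{eq:AG} gives
\[
\theta'(t)=\sum_{x\in\mathcal X}\lambda_x\Big(2C\sum_{d\text{ near }x}I_d-I_x\Big)
\ge\sum_{x\in\mathcal X}\lambda_x\Big(I_x-2Cp^*\sum_{y\in\mathcal X\text{ near }x}I_y\Big).
\]
The ratio $\lambda_x/\lambda_y$ is bounded for near sites. Thus the right side is non-negative when $\ep$ is small, and $\theta(t)\ge\theta(0)>0$.

For $t$ large, there are no jump marks left in any given box. Let $G^+$ be the graph $G$ with no jumps and with $q_d=\bar q_i$ for $d$ of type $i$. We have shown that $G^+$ connects $\Lambda_k$ to arbitrarily large distances with probability at least $\theta(0)$. Therefore it has an infinite cluster.

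\medskip\noindent{\bf Step 3: the contradiction.}
Let $G^-$ be the graph on $\{g\le0\}$ formed by the nearest-neighbour edges and by those diagonals for which the mark of the \emph{other} diagonal of the same square is closed. By \eqref{eq:sym} and the identity $\bar q_1+\bar q_2=1$, it has the law of a translate of $G^+$. So it has an infinite cluster almost surely.

The drawings of $G^+$ and $G^-$ are disjoint. By Lemma~\ref{lem:circ}, every square is surrounded by a closed walk of $G^+$. Hence all clusters of $G^-$ are finite, a contradiction. \qed

\subsection{Proof of Proposition~\ref{prop:AG}}

We first flatten the two replicas near a pivotal jump, and then modify them locally.

\subsubsection{Flattening}

\begin{lemma}\label{lem:inv}
For every state of the marks and every even $j$ with $|j|\ge j_0$, the event $\calE$ is invariant under flipping a finite component $K$ of $\{g\ne j\}$.
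\end{lemma}

\begin{proof}
Let $\bar K$ be the union of $K$ and the finite nearest-neighbour components of its complement. Let $\Gamma$ be the set of sites outside $\bar K$ which have a nearest neighbour in $\bar K$. Then $g=j$ on $\Gamma$, both before and after the flip. Moreover, $\Gamma$ is connected by nearest-neighbour and diagonal steps \cite{Tim}.

Let $N$ be the set of sites within distance $R$ of $\Gamma$. It is nearest-neighbour connected. In both configurations, $g$ is non-zero on $N$ and has the sign of $j$. Any step of length at most $R$ between $\bar K$ and its complement has both endpoints in $N$.

Suppose that $j>0$. An infinite nearest-neighbour path in $\{g<j_0\}$ cannot meet $\Gamma$, so it avoids $\bar K$. Thus $\calN$ is unaffected, and on $\calN$ we have $\Lambda_k\not\subset\bar K$. Now take an infinite path of $G$ from $\Lambda_k$ which meets $\bar K$. Its last exit from $\bar K$ lands in $N$. Either it first enters $\bar K$ from a site of $N$, or it starts in $\bar K$, in which case $\Lambda_k$ meets $\Gamma$. In both cases it can be rerouted through $N$, and the new path is present in both configurations.

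Suppose that $j<0$. Then an infinite path of $G$ avoids $\bar K$. So the second condition in $\calE$ is unaffected, and it implies $\Lambda_k\not\subset\bar K$. A path witnessing $\calN$ can then be rerouted through $N$ as above.
\end{proof}

Write $\osc\psi$ for the difference between the maximum and the minimum of $\psi$ on $F:=x+Q$. Let $\calP$ be the event that the jump mark at $x$ is pivotal.

\begin{lemma}\label{lem:flat}
There is $C_1=C_1(r)$ such that $\bbP[\calP]\le C_1\,\bbP[\calP,\ \osc g\le2j_0,\ \osc S\le2j_0]$.
\end{lemma}

\begin{proof}
Condition on the marks. Let $\psi\in\{g,S\}$, with $j_\pm$ as in Corollary~\ref{cor:levels}. Let $\calP'$ be any event which is invariant under flips of finite components of $\{\psi\neq j\}$, for all $j\ge j_+$ and all $j\le j_-$. We claim that, for even $\ell>2j_0$,
\begin{equation}\label{eq:fold}
\bbP[\calP',\ \osc\psi=\ell]\le2^{|F|+1}\,\bbP[\calP',\ \osc\psi=\ell-2].
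\end{equation}
If $\osc\psi=\ell$, then $\max_F\psi\ge j_++2$ or $\min_F\psi\le j_--2$. For $j\ge j_+$, consider
\[
\calA_j:=\calP'\cap\Big\{\min_F|\psi-j|=0,\ \max_F|\psi-j|=\ell-2\Big\}.
\]
This event is invariant under flips at level $j$, and it contains $\calP'\cap\{\osc\psi=\ell,\ \max_F\psi=j+2\}$. Its intersection with $\{\psi\le j\text{ on }F\}$ is $\calP'\cap\{\osc\psi=\ell-2,\ \max_F\psi=j\}$. Apply Lemma~\ref{lem:refl} and sum over $j\ge j_+$. Treating the minimum in the same way gives \eqref{eq:fold}.

Since $\osc\psi\le8\rho$, iterating \eqref{eq:fold} bounds $\bbP[\calP']$ by a constant times $\bbP[\calP',\ \osc\psi\le2j_0]$. We use this twice. First take $\psi=g$ and $\calP'=\calP$, which is allowed by Lemma~\ref{lem:inv}. Then take $\psi=S$ and $\calP'=\calP\cap\{\osc g\le2j_0\}$, an event which does not involve $S$.
\end{proof}

\subsubsection{The local modification}

To lighten the notation, we centre the coordinates at $x$. Let $\partial Q$ be the set of sites of $Q$ with a nearest neighbour outside $Q$.

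\begin{lemma}\label{lem:surgery}
Let $\omega$ be a configuration in $\calP$ in which the mark at $x$ is closed, $\osc g\le2j_0$ and $\osc S\le2j_0$. By changing heights in $Q\setminus\partial Q$, changing marks of diagonals in $Q$, and closing some jump marks near $x$, one can obtain a configuration in which either a diagonal in $Q$ is pivotal, or a jump mark near $x$ is open and pivotal.
\end{lemma}

This lemma and Lemma~\ref{lem:flat} imply Proposition~\ref{prop:AG}. Indeed, the mark at $x$ is independent of the event in Lemma~\ref{lem:flat}, and is closed with probability at least $1/2$. Given the heights outside $Q\setminus\partial Q$ and the marks not near $x$, there are boundedly many configurations. The listed changes decrease the probability of a configuration by at most a bounded factor, because no jump mark is opened. Finally, the probability that the mark at $y$ is open and pivotal is $p_yI_y$.

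\begin{proof}[Proof of Lemma~\ref{lem:surgery}]
In $\omega$, the event $\calN$ holds and $\Lambda_k$ is not connected to infinity in $G$. Since the mark at $x$ is pivotal, $X$ contains both a positive and a non-positive site. Hence $|g|\le2j_0$ on $Q$. The oscillations of $h$ and $h'$ on $Q$ are at most $2j_0$. So any two values taken by $h$ and $h'$ on $Q$ differ by at most $M-4$.

\medskip\noindent{\bf Step 1: clearing the jumps.}
Replace $h$ by $h^X$, as defined in \eqref{eq:raise}. This changes $h$ only within distance $M$ of $X$, and the new configuration lies in $\calE$. Now close, one at a time, the jump marks at the sites $y$ such that $y+X$ meets $Q$. If $\calE$ fails at some stage, then just before that stage we have an open pivotal jump mark, and we are done.

Assume that this does not happen. Keep all these marks closed, and return to the original heights of $\omega$. The first and last visits to $Q$ of the path which we have just found give two positive sites $u,v\in\partial Q$. The site $u$ is connected to $\Lambda_k$, and $v$ is connected to infinity, by paths which use no site of $Q\setminus\partial Q$ and no diagonal in $Q$. The sites $u$ and $v$ are not connected to each other. Sliding each of them to the end of its positive arc of $\partial Q$, we may assume that $g_u=g_v=2$.

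Call two sites $w,w'$ \emph{linked} if $h_w-h'_{w'}>|w-w'|$, or if the same holds with $w$ and $w'$ exchanged. By the Lipschitz property, every shortest lattice path between linked sites is positive. In particular, $u$ and $v$ are not linked.

\medskip\noindent{\bf Step 2: prescribing the heights on three paths.}
Let
\[
\gamma_u:=\{u+s\,n_u:0\le s\le2M\},\qquad\gamma_v:=\{v+s\,n_v:0\le s\le2M\},
\]
where $n_u,n_v\in\{\pm1\}^2$ are chosen as follows. Up to a reflection of the picture, $u$ has non-negative coordinates, and we take $n_u=(-1,-1)$. If $|u-v|<9M$, take $n_v=n_u$. Otherwise choose $n_v$ from the quadrant containing $v$, by the same rule as for $u$. Let $\gamma_0$ be a shortest lattice path between the inner endpoints of $\gamma_u$ and $\gamma_v$. Then
\begin{enumerate}[label=(D\arabic*),noitemsep]
\item $|z-w|\ge\min(|u-w|,M)$ for $z\in\gamma_u$ and $w\in\partial Q$, and likewise for $\gamma_v$;
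\item $|z-z'|\ge\min(|u-v|,M)$ for $z\in\gamma_u$ and $z'\in\gamma_v$;
\item $\gamma_0$ is at distance at least $2M$ from $\partial Q$.
\end{enumerate}
To see this, let $\ell(z):=z_1-z_2$, which is constant on $\gamma_u$. We always have $|z-z'|\ge|\ell(z)-\ell(z')|$, with equality when both points lie on the union of the top and right sides of $Q$. The other two sides are at distance at least $7M$ from $\gamma_u$. If $|u-v|<9M$, then $v$ also lies on the top or right side, and these remarks apply to $\gamma_v$ as well. If $|u-v|\ge9M$, then (D2) holds because each path stays within distance $4M$ of its starting point.

We now prescribe new values of $(h,h')$ on $\mathcal T:=\partial Q\cup\gamma_u\cup\gamma_v\cup\gamma_0$. On $\partial Q$, keep the old values. On $\gamma_u$, use the constant pair $(h_u,h_u-2)$, and on $\gamma_v$, use $(h_v,h_v-2)$.

By (D2), there is a height function $\varphi$ equal to $h_u$ on $\gamma_u$ and to $h_v$ on $\gamma_v$. After truncation, its values lie within distance $1$ of the interval between $h_u$ and $h_v$. On $\gamma_0$, use the pair $(\varphi,\varphi-2)$.

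Any two prescribed values differ by less than $M$. By (D1)--(D3), both sets of data are $1$-Lipschitz on $\mathcal T$, and they have the correct parity. From now on, $h_w$ and $h'_w$ denote these data when $w\in\mathcal T$. Extend them to $Q$ by
\[
\tilde h_z:=\max_{w\in\mathcal T}\big(h_w-|z-w|\big),\qquad\tilde h'_z:=\min_{w\in\mathcal T}\big(h'_w+|z-w|\big),
\]
and leave the heights outside $Q$ unchanged. For $z\in Q$, let $s(z)$ and $t(z)$ be sites attaining the maximum and the minimum, both equal to $z$ if $z\in\mathcal T$.

The new difference $\tilde g$ satisfies $\tilde g\le g\vee2$. Indeed, if $s(z),t(z)\in\partial Q$, then $\tilde h_z$ is at most the old value of $h_z$, and $\tilde h'_z$ is at least the old value of $h'_z$. If instead one of these two sites, say $w$, lies on one of the three paths, then $\tilde g_z\le\tilde g_w=2$ by the Lipschitz property. So $\calN$ still holds.

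\medskip\noindent{\bf Step 3: no nearest-neighbour connection is created.}
We claim that two sites of $\partial Q$ which are joined in $Q$ by a nearest-neighbour path in $\{\tilde g>0\}$ were already so joined in $\{g>0\}$.

If $\tilde g_z\ge2$, then $s(z)$ and $t(z)$ are linked for the new data. Suppose that $z$ and $z'$ are nearest neighbours with $\tilde g_z,\tilde g_{z'}\ge2$. Adding these two inequalities and using the triangle inequality gives
\[
\big(h_{s(z)}-h'_{t(z')}\big)+\big(h_{s(z')}-h'_{t(z)}\big)\ \ge\ 2+|s(z)-t(z')|+|s(z')-t(z)|.
\]
So one of the pairs $(s(z),t(z'))$ and $(s(z'),t(z))$ is linked. The path in the claim therefore yields a chain of linked sites of $\mathcal T$ with the same endpoints.

Linked sites are at distance less than $M$. Two distinct sites of $\gamma_u$ are not linked, since their distance is at least $2$, and the same holds for $\gamma_v$. By (D2), a link between $\gamma_u$ and $\gamma_v$ would give a link between $u$ and $v$, so there is none. By (D3), a site which is linked to $\partial Q$ neither belongs to $\gamma_0$ nor is linked to it.

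Thus the chain consists of sites of $\partial Q$ and of isolated visits to $\gamma_u\cup\gamma_v$. By (D1), it remains a chain when each site of $\gamma_u$ is replaced by $u$, and each site of $\gamma_v$ by $v$. We obtain a chain of linked sites of $\partial Q$ for the original heights. This proves the claim.

\medskip\noindent{\bf Step 4: conclusion.}
Use the heights $(\tilde h,\tilde h')$, and close the marks of all diagonals in $Q$. By Step 3, $\Lambda_k$ is not connected to infinity. Now open, one at a time, the marks of the diagonals along $\gamma_u$ and $\gamma_v$. At the end, $u$ is connected to $v$ through $\gamma_u$, $\gamma_0$ and $\gamma_v$, so $\calE$ holds. At some stage, therefore, one of these diagonals is pivotal.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}

Let $\bar\Omega$ be the compact space obtained by adding to $\Omega$ the two constant configurations $\pm\infty$. Suppose that the corollary fails along a sequence $(n,\xi_n,m_n)$. After increasing $K$, we may assume that each $m_n$ is even and that the even sites contribute a positive amount to the average.

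Lower the heights by $m_n$, and average $\mu^{\xi_n}_{\Lambda_n}$ over the translations in $\bbL\cap\Lambda_n$. Any subsequential limit on $\bar\Omega$ is $\bbL$-invariant and gives positive mass to $\Omega$. Conditioned on $\Omega$, it is a Gibbs measure. This contradicts Theorem~\ref{thm:main}. \qed

\section{Discussion}\label{sec:disc}

The condition $\Delta>0$ is exactly what leaves some saddles unused by both sides. The unperturbed model is delocalised for $-1\le\Delta\le0$ as well \cite{GL}, but in that range the two replicas offer no spare connections.

\begin{question}
Does Theorem~\ref{thm:main} hold for $-1<\Delta\le0$?
\end{question}

Monotonicity enters through the FKG inequality, in Lemma~\ref{lem:refl}, Lemma~\ref{lem:circ} and Proposition~\ref{prop:assoc}. We expect that it is not needed for the result.

\begin{question}
Is square ice delocalised under every sufficiently small even local perturbation?
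\end{question}

Finally, the argument is qualitative, and the flattening of $S$ uses the symmetry $h\mapsto-h$.

\begin{question}
Is the variance of the perturbed model logarithmic? Does delocalisation persist at non-zero slopes?
\end{question}

\appendix
\section{A positively associated Gibbs measure}

We prove Proposition~\ref{prop:assoc}. The measure will be a limit of measures on tori, with a vanishing single-site potential which selects the height. For $F:\Z\to\mathbb R$ bounded and $\nu$ an $\bbL$-invariant measure, write $\nu(F):=\frac12\nu[F(h_0)+F(h_{e_1})]$.

Consider height functions on the torus $(\Z/L\Z)^2$, with $L$ even and large, and give them the weights of the perturbed model. Let $Z_L$ be the total weight of those with $h_0=0$.

\begin{lemma}\label{lem:torus}
Let $\nu$ be an ergodic $\bbL$-invariant Gibbs measure and let $|F|\le2$. For small $\eta>0$ and all large $L$, the height functions on the torus with
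\[
|h|\le2L\qquad\text{and}\qquad L^{-2}\sum_xF(h_x)\le\nu(F)+C\eta
\]
have total weight at least $e^{-C\eta L^2}Z_L$. The constant $C$ depends only on the model.
\end{lemma}

\begin{proof}
Let $B_1\subset B_2$ be concentric boxes whose sides are $(1-16\eta)L$ and $(1-8\eta)L$, up to rounding. We may assume that $0\notin B_1$. For a height function $\zeta$ on $B_1^c$, let $Z(\zeta)$ be the total weight of its extensions to the torus.

For $j\in\Z$, the four functions theorem \cite{AD} gives
\[
Z(\zeta)\,Z(2j-\zeta)\le Z(j+|\zeta-j|)\,Z(j-|\zeta-j|).
\]
By evenness, this reads $Z(\zeta)\le Z(j+|\zeta-j|)$. Folding repeatedly at $j=\min\zeta+1$, we arrive at a function with only two values. Hence $Z(\zeta)\le Z(\zeta_0)$, where $\zeta_0$ is the height function with values in $\{0,1\}$. Summing over $\zeta$ gives $Z_L\le2^{|B_1^c|}Z(\zeta_0)$.

By the ergodic theorem and the argument for \eqref{eq:sublinear}, for large $L$ there is $\xi\in\Omega$ with two properties. First, $|\xi|\le\eta L$ within distance $R$ of $B_2$. Second, with $\mu^\xi_{B_2}$-probability at least $1/2$, the average of $F(h_x)$ over $B_2$ is at most $\nu(F)+\eta$.

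By Lipschitz extension, there is a height function $\zeta$ on $B_1^c$ which equals $\zeta_0$ within distance $R$ of $B_1$, and equals $\xi$ on the sites outside $B_2$ within distance $R$ of $B_2$. Only $O(\eta L^2)$ cells avoid $B_1$, so $Z(\zeta)\ge e^{-C\eta L^2}Z(\zeta_0)$.

Consider all the height functions which agree with $\zeta$ outside $B_2$. They satisfy $|h|\le2L$, their total weight is at least $Z(\zeta)$, and their law in $B_2$ is $\mu^\xi_{B_2}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:assoc}]
Let $f:\Z\to(-1,1)$ be strictly increasing, with limits $\pm1$ at $\pm\infty$. Set
\[
F_t:=tf-\mathbf 1_{\{0,1\}},\qquad m(t):=\inf_\nu\nu(F_t),
\]
where the infimum is over the $\bbL$-invariant Gibbs measures. The function $m$ is concave. Since Gibbs measures can be raised by any even integer, $m(0)<0$. Fix $|t|<1$ such that $m(t)<-|t|$ and $m$ is differentiable at $t$. Every minimiser $\nu$ at $t$ then satisfies $\nu(f)=m'(t)$.

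For $\kappa>0$, restrict the height functions on the torus to $|h|\le2L$, and multiply their weights by $\exp[-\kappa\sum_xF_t(h_x)]$. The resulting probability measure $\mu_{L,\kappa}$ is $\bbL$-invariant, and it is positively associated by \cite{FKG}. Before the multiplication, the total weight is at most $(4L+1)Z_L$. Apply Lemma~\ref{lem:torus} with $\eta$ arbitrarily small and $\nu$ an ergodic near-minimiser. It gives
\[
\limsup_{L\to\infty}\mu_{L,\kappa}(F_t)\le m(t).
\]
Let $L\to\infty$ and then $\kappa\to0$ along subsequences. We obtain an invariant, positively associated measure $\mu$ on $\bar\Omega$, which satisfies the Gibbs property on $\Omega$ and has $\mu(F_t)\le m(t)$.

The two infinite configurations give $F_t$ the values $\pm t$, which exceed $m(t)$. So $\mu$ is supported on $\Omega$, and almost every ergodic component of $\mu$ is a minimiser. Consequently, the spatial average of $f(h_x)$ is almost surely constant.

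It remains to prove weak mixing, for which we use the covariance comparison of Newman \cite{New}. Let $\chi$ be the indicator that $h\ge\zeta$ on a finite set $V$, for some fixed $\zeta$. For $A$ large, both $\chi$ and $A\sum_{x\in V}f(h_x)-\chi$ are increasing. We take their spatial averages along $\bbL$. The average of $f(h_x)$ over each of the two parity classes is constant, because these two averages are positively correlated and have a constant sum. The averages of our two functions therefore have a constant sum too. Being positively correlated, each of them is constant.

So, for any two such indicators, the covariances between one and the translates of the other tend to zero in the Ces\`aro sense. These covariances are non-negative. The indicators span a dense subspace of $L^2(\mu)$, and hence $\mu$ is weakly mixing.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AD} R.~Ahlswede and D.~E.~Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).
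\bibitem{ADTW} M.~Aizenman, H.~Duminil-Copin, V.~Tassion and S.~Warzel. Emergent planarity in two-dimensional Ising models with finite-range interactions. \emph{Invent. Math.} 216 (2019).
\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991).
\bibitem{BBR} P.~Balister, B.~Bollob\'as and O.~Riordan. Essential enhancements revisited. arXiv:1402.0834.
\bibitem{BPR} R.~Bauerschmidt, J.~Park and P.-F.~Rodriguez. The Discrete Gaussian model, I and II. \emph{Ann. Probab.} 52 (2024).
\bibitem{BK} R.~M.~Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121 (1989).
\bibitem{CPST} N.~Chandgotia, R.~Peled, S.~Sheffield and M.~Tassy. Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$. \emph{Comm. Math. Phys.} 387 (2021).
\bibitem{DHLRR} H.~Duminil-Copin, M.~Harel, B.~Laslier, A.~Raoufi and G.~Ray. Logarithmic variance for the height function of square-ice. \emph{Comm. Math. Phys.} 396 (2022).
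\bibitem{DKMO} H.~Duminil-Copin, A.~Karrila, I.~Manolescu and M.~Oulamara. Delocalization of the height function of the six-vertex model. \emph{J. Eur. Math. Soc.} 26 (2024).
\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).
\bibitem{FKG} C.~M.~Fortuin, P.~W.~Kasteleyn and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22 (1971).
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{GKN} A.~Gandolfi, M.~S.~Keane and C.~M.~Newman. Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses. \emph{Probab. Theory Related Fields} 92 (1992).
\bibitem{GMT} A.~Giuliani, V.~Mastropietro and F.~L.~Toninelli. Height fluctuations in interacting dimers. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53 (2017).
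\bibitem{GRT} A.~Giuliani, B.~Renzi and F.~L.~Toninelli. Weakly non-planar dimers. \emph{Probab. Math. Phys.} 4 (2023).
\bibitem{GL} A.~Glazman and P.~Lammers. Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models. \emph{Comm. Math. Phys.} 406 (2025).
\bibitem{GP} A.~Glazman and R.~Peled. On the transition between the disordered and antiferroelectric phases of the 6-vertex model. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{Lam} P.~Lammers. Height function delocalisation on cubic planar graphs. \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem{LT} P.~Lammers and M.~Tassy. Macroscopic behavior of Lipschitz random surfaces. arXiv:2004.15025.
\bibitem{LL} B.~Laslier and E.~Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.
\bibitem{Lis} M.~Lis. On delocalization in the six-vertex model. \emph{Comm. Math. Phys.} 383 (2021).
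\bibitem{New} C.~M.~Newman. Normal fluctuations and the FKG inequalities. \emph{Comm. Math. Phys.} 74 (1980).
\bibitem{Pel} R.~Peled. High-dimensional Lipschitz functions are typically flat. \emph{Ann. Probab.} 45 (2017).
\bibitem{She} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).
\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).
\end{thebibliography}

\end{document}
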